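\documentclass[reqno,10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\CP}{C_{\mathrm P}}
\newcommand{\tf}{t_{\mathbf f}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Rapid mixing of the stochastic billiard in every convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a particle that flies freely in a convex body $K\subset\R^n$ and leaves the wall according to Knudsen's cosine law. Its successive wall positions form the stochastic billiard, or shake-and-bake, Markov chain. Earlier polynomial bounds on its mixing time require bounded curvature, which excludes polytopes. We prove that in every convex body the absolute spectral gap is at least $c\,r^2/(n^2\CP)$, where $r$ is the inradius, $\CP$ is the Poincar\'e constant of $K$, and $c$ is universal. The bound is attained, up to a universal factor, in every dimension $n\ge3$. The main step is a pointwise comparison of flights in planar sections of $K$, valid outside a defect that occupies a small fraction of each flight.
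\end{abstract}

\maketitle

\begin{center}\textsc{Introduction}\end{center}
\smallskip

Free flight between diffusive reflections is the basic model of a highly rarefied gas in a vessel. It is also a classical Monte Carlo method for sampling the boundary of a convex set \cite{LR,SB}. Let $K\subset\R^n$, $n\ge2$, be a convex body, that is, a compact convex set with nonempty interior. We assume no smoothness. Let $\sigma$ be the surface measure on $\p K$ and $\bar\sigma=\sigma/\sigma(\p K)$. The outward unit normal $\nu(p)$ is unique at $\sigma$-almost every $p$, and we call such points \emph{regular}. We write $\mathrm d\omega$ for the uniform probability measure on $\Sp^{n-1}$.

A particle at a regular point $p$ leaves the wall in a direction drawn from
\begin{equation}\label{cosine}
\kappa^{-1}\big(-\omega\cdot\nu(p)\big)_+\dd\omega,\qquad \kappa:=\int(\omega_1)_+\dd\omega
\qquad\text{(cosine law)},
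\end{equation}
and moves on a straight line until it meets $\p K$ again. Its wall positions $X_0,X_1,\dots$ form a Markov chain, the \emph{stochastic billiard}. The transition operator $P$ is self-adjoint on $L^2(\sigma)$. A wall Maxwellian of any temperature gives the law \eqref{cosine} to the direction. So $(X_k)$ is also the sequence of wall positions of a molecule in a collisionless gas, whatever the temperature profile of the wall.

\bigskip
\noindent\textbf{Main Theorem.} The question is whether this chain mixes in a number of reflections polynomial in $n$ and in the ratio of the diameter $D$ to the inradius $r$.

Boender et al.\ \cite{SB} introduced the chain for polytopes in 1991, under the name running shake-and-bake, and proved that it converges to $\bar\sigma$. Evans \cite{Ev} and Comets, Popov, Sch\"utz and Vachkovskaia \cite{CPSV} proved geometric ergodicity in general classes of domains, without a polynomial bound in $n$. F\'etique \cite{Fe} gave explicit rates in planar domains under curvature bounds. The kinetic literature on collisionless gases, for instance \cite{AG,Ber,JK}, concerns the rate in time for a fixed domain. The closest result is due to Dieker and Vempala \cite{DV}. They proved a mixing bound that is polynomial in $n$, in $D$, and in an upper bound on the curvature of $\p K$. It says nothing for a body with edges. To our knowledge no polynomial bound was known for general convex bodies, or for polytopes, the case for which the algorithm was designed.

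We answer the question for all convex bodies, with the optimal bound. Let $\CP=\CP(K)$ be the least constant such that
\[
\int_K\psi^2\dd x\le\CP\int_K|\nabla\psi|^2\dd x\qquad\text{whenever }\int_K\psi\dd x=0 .
\]
Let $L^2_0(\sigma)$ be the space of functions of mean zero, and define the absolute spectral gap by
\[
\gamma(K):=1-\|P\|_{L^2_0(\sigma)\to L^2_0(\sigma)} .
\]

\begin{theorem}\label{thm:gap}
There is a universal constant $c>0$ with the following property. For every $n\ge2$ and every convex body $K\subset\R^n$ containing a ball of radius $r$,
\begin{equation}\label{gap}
\gamma(K)\ \ge\ c\,\frac{r^2}{n^2\,\CP(K)} .
\end{equation}
\end{theorem}

The Payne--Weinberger inequality $\CP\le D^2/\pi^2$ \cite{PW,Beb} gives
\[
\gamma(K)\ge c\,\frac{r^2}{n^2D^2}.
\]
If the uniform measure on $K$ has identity covariance, then one can take $r=1$ \cite{KLS}, and $\CP\le C\log n$ \cite{Kl}. Hence $\gamma(K)\ge c'/(n^2\log n)$, and any better bound on $\CP$ carries over. The theorem applies to the chain as defined above, with no lazy steps. Below, $\|\cdot\|_{\rm TV}$ is the supremum over Borel sets.

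\begin{theorem}\label{thm:mix}
Let $K$ be a convex body of diameter $D$, and let $\gamma=\gamma(K)$.
\begin{enumerate}
\item If $X_0$ has density at most $M$ with respect to $\bar\sigma$, then
\[
\|\mathrm{law}(X_k)-\bar\sigma\|_{\rm TV}\le\sqrt M\,e^{-\gamma k}.
\]
One can take $M=(D/\delta)^{n-1}$ if $X_0$ is the end of a uniformly random ray from a point of $K$ at distance $\delta>0$ from $\p K$.
\item If $X_0=p$ is any regular point, then for every $\delta>0$,
\[
\|\mathrm{law}(X_{k+1})-\bar\sigma\|_{\rm TV}\le\mathbb P\big(|X_1-p|<\delta\big)+\kappa^{-1/2}(D/\delta)^{(n-1)/2}e^{-\gamma k}.
\]
\end{enumerate}
In particular, let $K$ be a polytope, and let $p$ lie in a facet, at distance at least $\delta\in(0,D]$ from the hyperplanes of the other facets. Then the chain started at $p$ is within $\eta\in(0,1)$ of $\bar\sigma$ after
\[
C\,\frac{n^2\CP}{r^2}\Big(n\log\frac{2D}{\delta}+\log\frac1\eta\Big)
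\]
reflections, where $C$ is universal. The bound does not depend on the number of facets.
\end{theorem}

\begin{theorem}\label{thm:sharp}
For $n\ge3$ and $a\ge1$, the box $K=[-1,1]^{n-1}\times[-a,a]$ has $r=1$ and satisfies
\[
\gamma(K)\le C\,\frac{r^2}{n^2\CP(K)}
\]
with a universal constant $C$.
\end{theorem}

\begin{remark}
If the curvature of $\p K$ is at most $\mathcal C$, then $K$ contains a ball of radius $1/\mathcal C$. So in the setting of \cite{DV} the relaxation time is $O(n^2\mathcal C^2D^2)$. The order $r^2/(n^2D^2)$ is also the one that Lov\'asz and Vempala \cite{LV} obtained for hit-and-run, a walk in the interior of $K$; see \cite{CE} for a refinement through isoperimetry. We do not optimize $c$. All our statements count reflections, not physical time.
\end{remark}

\medskip
\noindent\textbf{Difficulties and Ideas.} Parts of our argument resemble the method that Jin and Kim \cite{JK} used to prove exponential mixing of a gas under gravity above a diffusive wall. They change variables from the velocity at the wall to the landing point. This gives a pointwise Doeblin-type bound, which fails on a set that they call the unreachable defect. They control the defect by an energy estimate whose weight is a function of the exit time. They then use the smoothing effect of flights to reach $L^\infty$.

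There are two obstacles to using this scheme here. First, a pointwise minorization in $\R^n$ has a constant that is exponentially small in $n$. Second, the kernel of $P$ vanishes between two points of the same facet and is singular near edges. We extend a function $f$ on $\p K$ to the function $F(x,\omega)$ equal to $f$ at the end of the ray from $x$ in direction $\omega$, and we proceed in four steps.

1) \emph{Comparison up to a defect} (Proposition \ref{prop:micro}). Two rays from $x$ span a plane, and we work in that plane, where the constants are universal. If the rays end at $a$ and $b$, we charge $f(a)-f(b)$ to the flight from $a$ to $b$. This works unless the tangent line at one end passes too close to the other end. When that happens we reverse one of the rays. The key geometric fact is that both choices fail on at most a fraction $2\e$ of any flight, in any convex body (Lemma \ref{lem:defect}). So $F$ is close to its average over directions, up to a defect $O(\e)\|F\|^2$.

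2) \emph{Absorbing the defect} (Proposition \ref{prop:bulk}). We control that average with a test function built from a Neumann problem. This duality is a standard tool of hypocoercivity, and we take it from Esposito, Guo, Kim and Marra \cite{EGKM}; see \cite{EL} for a dimension-free use in convex domains. The error from step 1 enters with a universal coefficient, so a fixed $\e$ suffices.

3) \emph{A weighted estimate} (Proposition \ref{prop:wall}). The first two steps weight each flight by its length, so they miss the short flights near edges. We recover these with the classical multiplier $x\cdot\omega$. Like the exit time in \cite{JK}, it changes at unit rate along a flight.

4) \emph{The negative spectrum} (Proposition \ref{prop:odd}). A thin body has spectrum near $-1$. We bound its distance from $-1$ by a second pointwise comparison in planar sections.

The smoothing effect of a single flight then gives Theorem \ref{thm:mix}.

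\tableofcontents

\section{Background}

We choose the origin so that $B(0,r)\subset K$. Then $|x|\le D$ on $K$ and $x\cdot\nu(x)\ge r$ on $\p K$. The letter $C$ denotes universal constants, $|K|$ is the volume of $K$, and $s_n$ is the area of $\Sp^{n-1}$. Throughout, $f$ is a bounded real Borel function on $\p K$.

\subsection{Flights and changes of variables}

\begin{definition}[Flights]
For $x\in\inte K$ and $\omega\in\Sp^{n-1}$, set
\[
\tf(x,\omega):=\max\{s:x+s\omega\in K\},\qquad x^\omega:=x+\tf(x,\omega)\,\omega .
\]
A \emph{flight} is an oriented chord of $K$ that meets $\inte K$. We write $p$ for its starting point, $q$ for its end, $\omega$ for its direction and $\ell=|q-p|$ for its length. It lies on a line $y+\R\omega$ with $y\in\omega^\perp$, and we give the set of flights the measure $\mathrm dm:=\mathrm dy\dd\omega$. For $x\in K$, $\ell(x,\omega)$ is the length of the chord through $x$ parallel to $\omega$.
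\end{definition}

For a regular point $a$, let
\[
h_a(y):=(a-y)\cdot\nu(a)
\]
be the distance from $y\in K$ to the tangent hyperplane at $a$. This function is affine, nonnegative on $K$ and positive on $\inte K$. The next formulas are classical; see \cite{Sa}.

\begin{lemma}\label{lem:cov}
For fixed $x\in\inte K$, the image of $\mathrm d\omega$ under $\omega\mapsto x^\omega$ is
\begin{equation}\label{solid}
\frac{h_a(x)}{s_n|a-x|^n}\dd\sigma(a).
\end{equation}
For fixed $\omega$, the image of $\mathrm dx$ under $x\mapsto x^\omega$ is
\begin{equation}\label{parallel}
\ell(a,\omega)\,(\omega\cdot\nu(a))_+\dd\sigma(a).
\end{equation}
Moreover,
\begin{gather}
\mathrm dm=(-\omega\cdot\nu(p))_+\dd\sigma(p)\dd\omega=(\omega\cdot\nu(q))_+\dd\sigma(q)\dd\omega
=\frac{h_p(q)\,h_q(p)}{s_n|p-q|^{n+1}}\dd\sigma(p)\dd\sigma(q),\label{dm}\\
\int_K\int\Psi(x,\omega)\dd\omega\dd x=\int\int_0^\ell\Psi(p+s\omega,\omega)\dd s\dd m .\label{santalo}
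\end{gather}
\end{lemma}

\begin{proof}
The orthogonal projection from $\p K$ to $\omega^\perp$ has Jacobian $|\omega\cdot\nu|$. The area formula and Fubini's theorem give \eqref{parallel}, \eqref{santalo} and the first two expressions in \eqref{dm}. The central projection $a\mapsto(a-x)/|a-x|$ has Jacobian $h_a(x)/|a-x|^n$, which gives \eqref{solid}. The same formula holds with center $x=p$, on the directions with $\omega\cdot\nu(p)<0$. Since $-\omega\cdot\nu(p)=h_p(q)/|p-q|$, the last expression in \eqref{dm} follows.
\end{proof}

In particular,
\begin{equation}\label{kernel}
P(p,\mathrm dq)=\frac{h_p(q)\,h_q(p)}{\kappa s_n|p-q|^{n+1}}\dd\sigma(q).
\end{equation}
So the chain almost surely visits only regular points, and $P$ is self-adjoint.

We associate with $f$ the functions
\[
F(x,\omega):=f(x^\omega),\qquad\bar F(x):=\int F(x,\omega)\dd\omega .
\]
The function $F$ equals $f(q)$ along each flight. We write $\langle F\rangle$ for the mean of $F$ over $K\times\Sp^{n-1}$, $\|\cdot\|$ for the norm of $L^2(\mathrm dx\dd\omega)$, and $|\cdot|_\sigma$, $(\cdot,\cdot)_\sigma$ for the norm and inner product of $L^2(\sigma)$. Define
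\begin{equation}\label{forms}
\cE^\pm(f):=\int\big(f(p)\pm f(q)\big)^2\dd m=2\kappa\,\big(f,(I\pm P)f\big)_\sigma,
\qquad
\cW(f):=\int\ell\,\big(f(p)-f(q)\big)^2\dd m .
\end{equation}
Clearly $\cW(f)\le D\,\cE^-(f)$. By \eqref{santalo},
\begin{equation}\label{formsbulk}
\cE^\pm(f)=\int_K\int\frac{\big(F(x,\omega)\pm F(x,-\omega)\big)^2}{\ell(x,\omega)}\dd\omega\dd x,
\qquad
\cW(f)=\int_K\int\big(F(x,\omega)-F(x,-\omega)\big)^2\dd\omega\dd x .
\end{equation}

Let $\mathrm d\Pi$ be the invariant probability measure on two-dimensional subspaces of $\R^n$. A \emph{section} is a planar convex body $S=K\cap(y+\Pi)$ that meets $\inte K$, where $y\in\Pi^\perp$. We give the set of sections the measure $\mathrm d\lambda(S):=\mathrm dy\dd\Pi$. If $\mathrm d\theta$ is the uniform probability measure on the unit circle of $\Pi$, then
\begin{equation}\label{sections}
\int_K\int\Psi\dd\omega\dd x=\int\Big(\int_S\int\Psi\dd\theta\dd x\Big)\dd\lambda(S).
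\end{equation}
For $\theta\in\Pi$, the exit point $x^\theta$ is the same in $S$ and in $K$. Hence $\|F\|^2$, $\cE^\pm(f)$ and $\cW(f)$ are the $\lambda$-integrals of the same quantities computed in $S$ for $f|_{\p S}$. When $n=2$, the only section is $K$.

\subsection{Green's formula}

A standard Gaussian vector is $G=|G|\omega$, with $|G|$ independent of $\omega$. We have $\E|G|^3=(n+1)\E|G|$ and $\E|G|^4=n(n+2)$. This gives
\begin{equation}\label{kappa}
\kappa\,\E|G|=(2\pi)^{-1/2},\qquad(2\pi n)^{-1/2}\le\kappa\le(4n)^{-1/2}.
\end{equation}
It also gives, for a unit vector $\nu$, a vector $\xi$, and a symmetric matrix $M$ with Hilbert--Schmidt norm $|M|$,
\begin{gather}
\int(\omega\cdot\xi)(\omega\cdot\nu)_+\dd\omega=\frac{\xi\cdot\nu}{2n},\qquad
\int(\omega\cdot\xi)^2(\omega\cdot\nu)_+\dd\omega=\kappa\,\frac{|\xi|^2+(\xi\cdot\nu)^2}{n+1}\le\frac{2\kappa}{n}|\xi|^2,\label{mom1}\\
\int\Big(\omega\cdot M\omega-\frac{\tr M}{n}\Big)^2\dd\omega\le\frac{2|M|^2}{n^2}.\label{mom2}
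\end{gather}

\begin{lemma}\label{lem:green}
For every vector field $b\in H^1(\inte K;\R^n)$,
\begin{equation}\label{green}
\int_K\int F\;\omega\cdot(\omega\cdot\nabla)b\dd\omega\dd x
=\frac1n\int_{\p K}f\,b\cdot\nu\dd\sigma+\int\big(f(p)-f(q)\big)\,\omega\cdot b(p)\dd m .
\end{equation}
\end{lemma}

\begin{proof}
The domain is Lipschitz, so by density and the trace theorem we may assume $b\in C^1(\R^n)$. By \eqref{santalo}, the left side equals
\[
\int f(q)\big(\omega\cdot b(q)-\omega\cdot b(p)\big)\dd m .
\]
By \eqref{dm} and \eqref{mom1},
\[
\int f(q)\,\omega\cdot b(q)\dd m=-\int f(p)\,\omega\cdot b(p)\dd m=\frac1{2n}\int_{\p K}f\,b\cdot\nu\dd\sigma .
\]
Adding and subtracting $f(p)\,\omega\cdot b(p)$ gives \eqref{green}.
\end{proof}

\subsection{Convex geometry}

We use the following result of Kannan, Lov\'asz and Simonovits \cite[Theorem 4.1]{KLS}. If the uniform measure on a convex body in $\R^n$ has mean $\bar x$ and covariance $\Sigma$, then the body lies in $\bar x+\sqrt{n(n+2)}\,\Sigma^{1/2}B(0,1)$. In particular,
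\begin{equation}\label{kls}
D^2\le4n(n+2)\|\Sigma\|_{\rm op}.
\end{equation}
The estimates below are all expressed through the length
\begin{equation}\label{defT}
T:=\frac{\kappa\,n^2\,\CP}{r}.
\end{equation}

\begin{lemma}\label{lem:geom}
We have
\[
\tr\Sigma\le n\CP,\qquad D\le3n\sqrt{\CP},\qquad D\le11\,T,\qquad\frac{\kappa D^2}{r}\le9\,T,\qquad\sigma(\p K)\le\frac{n|K|}{r}.
\]
\end{lemma}

\begin{proof}
Testing the Poincar\'e inequality with affine functions gives $\|\Sigma\|_{\rm op}\le\CP$. With \eqref{kls}, this proves the first, second and fourth bounds.

Among sets of given volume, a ball has the least second moment about its center of mass. Hence $nr^2/(n+2)\le\tr\Sigma$, and so $r^2\le2n\CP$. By \eqref{kappa},
\[
Dr\le3\sqrt2\,n^{3/2}\CP\le6\sqrt\pi\;Tr,
\]
which proves the third bound. The last bound follows from $n|K|=\int_{\p K}x\cdot\nu\dd\sigma$.
\end{proof}

The next lemma is well known \cite[Chapter 3]{Gr}. We recall the proof because the constants matter.

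\begin{lemma}\label{lem:neumann}
Let $u\in L^2(K)$ have mean zero. There is $\phi\in H^2(\inte K)$ with $\Delta\phi=u$ in $K$, $\nabla\phi\cdot\nu=0$ on $\p K$, and
\[
\|\nabla^2\phi\|\le\|u\|,\qquad\|\nabla\phi\|\le\sqrt{\CP}\,\|u\| .
\]
\end{lemma}

\begin{proof}
The weak solution of mean zero satisfies $\|\nabla\phi\|^2=-\int u\phi\le\sqrt{\CP}\|u\|\|\nabla\phi\|$. If $\p K$ is smooth, then $\phi\in H^2$, and Reilly's identity \cite[Theorem 3.1.1.1]{Gr} reads
\[
\int_K(\Delta\phi)^2\dd x=\int_K|\nabla^2\phi|^2\dd x+\int_{\p K}\mathrm{II}(\nabla\phi,\nabla\phi)\dd\sigma .
\]
The second fundamental form $\mathrm{II}$ is nonnegative by convexity.

In general, take smooth convex bodies $K_j\supset K$ converging to $K$, and extend $u$ by zero. Let $\phi_j$ be the solution in $K_j$, normalized by $\int_K\phi_j=0$. The norms $\|\nabla\phi_j\|_{L^2(K_j)}$ are bounded, by the Payne--Weinberger inequality, and $\|\nabla^2\phi_j\|_{L^2(K_j)}\le\|u\|$. So a subsequence converges weakly in $H^2(\inte K)$. Since $|K_j\setminus K|\to0$, the limit is the weak solution in $K$.
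\end{proof}

\section{Pointwise comparison of flights up to a defect}

In this section we show that $F$ is almost independent of the direction. The constants depend neither on $K$ nor on $n$.

\begin{proposition}\label{prop:micro}
For every $\e\in(0,1)$,
\begin{equation}\label{micro}
\|F-\bar F\|^2\le24\,\e^{-2}\,\cW(f)+8\e\,\|F\|^2 .
\end{equation}
\end{proposition}

\subsection{Linked points in the plane}

In this subsection $n=2$, and we denote directions by $\theta$ and $\theta'$.

\begin{definition}[Linked points]
Two regular points $a,b\in\p K$ are \emph{linked from} $x\in\inte K$ if
\begin{equation}\label{linked}
h_a(b)\ge\e\,h_a(x)\qquad\text{and}\qquad h_b(a)\ge\e\,h_b(x).
\end{equation}
\end{definition}

\begin{lemma}\label{lem:linked}
Let $\mathcal L$ be the set of $(x,\theta,\theta')$ such that $x^\theta$ and $x^{\theta'}$ are linked from $x$. Then
\[
\iiint_{\mathcal L}\big(F(x,\theta)-F(x,\theta')\big)^2\dd\theta\dd\theta'\dd x\le4\e^{-2}\,\cW(f).
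\]
\end{lemma}

\begin{proof}
We change variables to $a=x^\theta$ and $b=x^{\theta'}$. By \eqref{solid}, the left side equals
\[
\iint\big(f(a)-f(b)\big)^2w(a,b)\dd\sigma(a)\dd\sigma(b),\qquad
w(a,b):=\frac1{4\pi^2}\int_{K_{a,b}}\frac{h_a(x)}{|x-a|^2}\,\frac{h_b(x)}{|x-b|^2}\dd x,
\]
where $K_{a,b}$ is the set of $x$ from which $a$ and $b$ are linked.

Every $x$ is at distance at least $|a-b|/2$ from $a$ or from $b$. Consider the part of $K_{a,b}$ where $|x-b|\ge|a-b|/2$. There \eqref{linked} gives
\[
\frac{h_b(x)}{|x-b|^2}\le\frac{4\,h_b(a)}{\e\,|a-b|^2}.
\]
It also confines $x$ to the strip $0<h_a(x)\le h_a(b)/\e$. In tangential and normal coordinates $(y,z)$ centered at $a$,
\[
\int_{\{0<h_a\le h_a(b)/\e\}}\frac{h_a(x)}{|x-a|^2}\dd x=\int_0^{h_a(b)/\e}\int_\R\frac{z}{y^2+z^2}\dd y\dd z=\frac{\pi\,h_a(b)}{\e}.
\]
The part where $|x-a|\ge|a-b|/2$ is symmetric. Therefore
\[
w(a,b)\le\frac4{\e^2}\cdot\frac{h_a(b)\,h_b(a)}{2\pi|a-b|^2}.
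\]
By \eqref{dm}, the last fraction is the density of $\ell\dd m$.
\end{proof}

\begin{lemma}[Size of the defect]\label{lem:defect}
Fix a flight with regular ends $p,q$, and fix a direction $\theta'$. Consider the points $x\in(p,q)$ such that $x^{\theta'}$ is regular and is linked from $x$ neither to $p$ nor to $q$. These points form a set of length at most $2\e\ell$.
\end{lemma}

\begin{proof}
Let $\theta$ be the direction of the flight. Let $E$ be the set of such points with $\theta\cdot\nu(x^{\theta'})\le0$. Reversing the flight covers the other sign, so it suffices to show that $E$ has diameter at most $\e\ell$.

Take $x_1,x_2\in E$ with $x_2=x_1+s\theta$ and $s>0$. Write $b_i=x_i^{\theta'}=x_i+t_i\theta'$. Since $b_1\in K$,
\[
0\le h_{b_2}(b_1)=s\,\theta\cdot\nu(b_2)+(t_2-t_1)\,\theta'\cdot\nu(b_2).
\]
Here $\theta\cdot\nu(b_2)\le0$, and $\theta'\cdot\nu(b_2)>0$ because $x_2$ is interior. Hence $t_2\ge t_1$.

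Next, $\theta\cdot\nu(b_1)\le0$ implies $h_{b_1}(q)\ge h_{b_1}(x_1)$. Since $b_1$ is not linked to $q$, the other inequality in \eqref{linked} fails, that is, $h_q(b_1)<\e h_q(x_1)$. As $h_q(b_1)=h_q(x_1)-t_1\theta'\cdot\nu(q)$, we get
\[
t_1\,\theta'\cdot\nu(q)>(1-\e)\,h_q(x_1)>0 .
\]
Using $h_q(b_2)\ge0$ and $t_2\ge t_1$, we obtain
\[
h_q(x_2)\ge t_2\,\theta'\cdot\nu(q)>(1-\e)\,h_q(x_1).
\]
On the flight, $h_q(x)$ is a positive multiple of $|q-x|$. So $|q-x_2|>(1-\e)|q-x_1|$, which means $s<\e|q-x_1|\le\e\ell$.
\end{proof}

\subsection{From the plane to every dimension}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:micro}}]
\textbf{Step 1.} Let $n=2$, and put $\Delta:=F(x,\theta)-F(x,\theta')$. Then
\[
2\|F-\bar F\|^2=\iiint\Delta^2\dd\theta\dd\theta'\dd x .
\]
For almost every triple, the four points $x^{\pm\theta},x^{\pm\theta'}$ are regular. Define
\[
\mathcal L_1:=\{(x,\theta,\theta'):(x,-\theta,\theta')\in\mathcal L\},\qquad
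\mathcal L_2:=\{(x,\theta,\theta'):(x,\theta,-\theta')\in\mathcal L\},
\]
and let the defect $\mathcal D$ be the complement of $\mathcal L\cup\mathcal L_1\cup\mathcal L_2$.

By Lemma \ref{lem:linked}, $\mathcal L$ contributes at most $4\e^{-2}\cW(f)$. On $\mathcal L_1$ we use
\[
\Delta^2\le2\big(F(x,\theta)-F(x,-\theta)\big)^2+2\big(F(x,-\theta)-F(x,\theta')\big)^2 .
\]
By \eqref{formsbulk} and Lemma \ref{lem:linked}, $\mathcal L_1$ contributes at most $(2+8\e^{-2})\cW(f)$. The same bound holds for $\mathcal L_2$.

On $\mathcal D$ we use $\Delta^2\le2F(x,\theta)^2+2F(x,\theta')^2$. The set $\mathcal D$ is symmetric in $\theta$ and $\theta'$, so the two terms have equal integrals. On $\mathcal D$, the point $x^{\theta'}$ is linked to neither end of the flight through $x$ with direction $\theta$. Fix $\theta'$. Since $F(x,\theta)$ is constant along that flight, \eqref{santalo} and Lemma \ref{lem:defect} give
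\[
\int_K\int\mathbf 1_{\mathcal D}\,F(x,\theta)^2\dd\theta\dd x\le\int2\e\ell\,f(q)^2\dd m=2\e\|F\|^2 .
\]
So $\mathcal D$ contributes at most $8\e\|F\|^2$. Altogether,
\begin{equation}\label{micro2}
\|F-\bar F\|^2\le12\,\e^{-2}\,\cW(f)+4\e\|F\|^2\qquad(n=2).
\end{equation}

\textbf{Step 2.} Let $n\ge3$. Take independent uniform directions $\omega,\omega'$, and let $\Pi$ be their span. By rotation invariance, $\Pi$ has law $\mathrm d\Pi$, and given $\Pi$ each of $\omega,\omega'$ is uniform on the unit circle of $\Pi$. Let $\bar F_\Pi(x)$ be the mean of $F(x,\cdot)$ over that circle. Adding and subtracting $\bar F_\Pi(x)$, we find
\[
\int\big(F(x,\omega)-\bar F(x)\big)^2\dd\omega=\tfrac12\,\E\big(F(x,\omega)-F(x,\omega')\big)^2
\le2\iint\big(F(x,\theta)-\bar F_\Pi(x)\big)^2\dd\theta\dd\Pi .
\]
We integrate over $x\in K$ and apply \eqref{micro2} in each section. By \eqref{formsbulk} and \eqref{sections}, the result is \eqref{micro}.
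\end{proof}

\section{The bulk $L^2$-estimate}

We now control $\bar F$ and absorb the defect. Recall the length $T$ from \eqref{defT}.

\begin{proposition}\label{prop:bulk}
We have
\[
\|F-\langle F\rangle\|^2\le C\,T\,\cE^-(f).
\]
\end{proposition}

\begin{lemma}\label{lem:macro}
If $\langle F\rangle=0$, then
\[
\|\bar F\|^2\le4\|F-\bar F\|^2+28\,T\,\cE^-(f).
\]
\end{lemma}

\begin{proof}
Take $\phi$ from Lemma \ref{lem:neumann} with $u=\bar F$, and use $b=\nabla\phi$ in \eqref{green}. Since $b\cdot\nu=0$ and $\Delta\phi=\bar F$, we obtain
\begin{equation}\label{dual}
\frac1n\|\bar F\|^2=-\int_K\int(F-\bar F)\Big(\omega\cdot\nabla^2\phi\,\omega-\frac{\Delta\phi}n\Big)\dd\omega\dd x
+\int\big(f(p)-f(q)\big)\,\omega\cdot b(p)\dd m .
\end{equation}
By \eqref{mom2}, the first term on the right is at most $\frac{\sqrt2}{n}\|F-\bar F\|\,\|\bar F\|$.

For the second term, we apply the divergence theorem to $x|b|^2$. Lemmas \ref{lem:geom} and \ref{lem:neumann} give
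\[
r\int_{\p K}|b|^2\dd\sigma\le n\|b\|^2+2D\|b\|\,\|\nabla b\|\le7n\,\CP\|\bar F\|^2 .
\]
Hence, by \eqref{dm} and \eqref{mom1},
\[
\int\big(\omega\cdot b(p)\big)^2\dd m\le\frac{2\kappa}{n}\cdot\frac{7n\CP}{r}\,\|\bar F\|^2=\frac{14\,T}{n^2}\,\|\bar F\|^2 .
\]
The Cauchy--Schwarz inequality in \eqref{dual} now yields
\[
\|\bar F\|\le\sqrt2\,\|F-\bar F\|+\big(14\,T\,\cE^-(f)\big)^{1/2}.
\]
Squaring proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:bulk}}]
Subtracting a constant from $f$, we may assume $\langle F\rangle=0$. By Lemma \ref{lem:geom}, $\cW(f)\le11\,T\,\cE^-(f)$. Lemma \ref{lem:macro} and Proposition \ref{prop:micro} then give
\begin{align*}
\|F\|^2=\|\bar F\|^2+\|F-\bar F\|^2&\le5\|F-\bar F\|^2+28\,T\,\cE^-(f)\\
&\le40\e\|F\|^2+\big(1320\,\e^{-2}+28\big)\,T\,\cE^-(f).
\end{align*}
The norm $\|F\|$ is finite, and the choice $\e=1/80$ completes the proof.
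\end{proof}

\section{The weighted estimate at the wall}

The norm $\|F\|^2=\int\ell f(q)^2\dd m$ gives little weight to wall points whose flights are short. The next estimate shows that $f$ cannot concentrate on such points unless $\cE^-(f)$ is large.

\begin{proposition}\label{prop:wall}
We have
\[
\frac{r}{2n}\,|f|_\sigma^2\le\|F\|^2+47\,T\,\cE^-(f).
\]
\end{proposition}

\begin{proof}
We apply \eqref{green} to $f^2$ with $b(x)=x$. Then $\omega\cdot(\omega\cdot\nabla)b=1$, so
\[
\frac1n\int_{\p K}f^2\,x\cdot\nu\dd\sigma=\|F\|^2+\int\big(f(q)^2-f(p)^2\big)\,\omega\cdot p\dd m .
\]
The left side is at least $\frac rn|f|_\sigma^2$. On the right we write
\[
f(q)^2-f(p)^2=\big(f(q)-f(p)\big)^2+2f(p)\big(f(q)-f(p)\big).
\]
The first term contributes at most $D\,\cE^-(f)$. By \eqref{dm} and \eqref{mom1},
\[
\int f(p)^2(\omega\cdot p)^2\dd m\le\frac{2\kappa D^2}{n}\,|f|_\sigma^2 .
\]
So the second term contributes at most
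\[
2\Big(\frac{2\kappa D^2}{n}\,\cE^-(f)\Big)^{1/2}|f|_\sigma\le\frac r{2n}\,|f|_\sigma^2+\frac{4\kappa D^2}{r}\,\cE^-(f).
\]
Finally, $D+4\kappa D^2/r\le47\,T$ by Lemma \ref{lem:geom}.
\end{proof}

\section{The negative spectrum}

Here we treat functions that change sign along most flights.

\begin{proposition}\label{prop:odd}
We have
\[
\|F\|^2\le C\,T\,\cE^+(f).
\]
\end{proposition}

We first prove a planar bound that depends on the shape of the section. We then show that at least half of the volume of $K$ lies in sections of acceptable shape.

\begin{lemma}\label{lem:oddplane}
Let $n=2$, and let $K$ have area $A$ and diameter $L$. Then
\[
\|F\|^2\le C\,\frac{L^3}{A}\,\cE^+(f).
\]
\end{lemma}

\begin{proof}
For a direction $e$, let $\mu_e$ be the law of $x^e$ when $x$ is uniform in $K$. Put
\[
c_e:=\int f\dd\mu_e,\qquad\eta^2:=\frac{2\pi L^3}{A^2}\,\cE^+(f).
\]

\textbf{Step 1.} Let $a,b$ be regular points with $e\cdot\nu(a)>0>e\cdot\nu(b)$. The points $b+\ell(b,e)e$ and $a-\ell(a,e)e$ lie in $K$. Evaluating $h_a$ at the first and $h_b$ at the second gives
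\[
h_a(b)\ge\ell(b,e)\,e\cdot\nu(a),\qquad h_b(a)\ge\ell(a,e)\,|e\cdot\nu(b)| .
\]
By \eqref{parallel} and \eqref{dm}, it follows that
\[
\mathrm d\mu_e(a)\dd\mu_{-e}(b)\le A^{-2}h_a(b)h_b(a)\dd\sigma(a)\dd\sigma(b)\le2\pi L^3A^{-2}\dd m .
\]
Integrating $(f(a)+f(b))^2$, we get for every $e$
\begin{equation}\label{vars}
\mathrm{Var}_{\mu_e}(f)+\mathrm{Var}_{\mu_{-e}}(f)+(c_e+c_{-e})^2\le\eta^2 .
\end{equation}

\textbf{Step 2.} We claim that for every $e$ there are directions $e_0=e,e_1,\dots,e_{13}=-e$ such that, for each $j$, the measures $\mu_{e_j}$ and $\mu_{e_{j+1}}$ dominate a common measure of mass $\beta:=1/(32\pi)$.

The claim is invariant under affine maps. By John's theorem we may therefore assume, in this step only, that $B(0,1)\subset K\subset B(0,2)$. Let $\Gamma_e$ be the set of $a\in\p K$ that make an angle at most $1/4$ with $e$. For a regular $a\in\Gamma_e$, the point $y=a-(a\cdot e)e$ satisfies $|y|\le1/2$ and $y^e=a$. Hence
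\[
\ell(a,e)\,e\cdot\nu(a)\ge h_a(y)\ge\tfrac12 .
\]
Since the area is at most $4\pi$, \eqref{parallel} gives $\mu_e\ge\sigma/(8\pi)$ on $\Gamma_e$. If $e$ and $e'$ make an angle at most $1/4$, then $\Gamma_e\cap\Gamma_{e'}$ subtends an angle at least $1/4$, and so has length at least $1/4$. As $13/4>\pi$, the claim follows.

\textbf{Step 3.} We use the triangle inequality in $L^2$ of the common measure. Together with \eqref{vars}, it gives
\[
\sqrt\beta\,|c_{e_j}-c_{e_{j+1}}|\le2\eta .
\]
Thus $|c_e-c_{-e}|\le26\eta/\sqrt\beta$. By \eqref{vars} again, $|c_e|\le C\eta$ and $\int f^2\dd\mu_e\le C\eta^2$. We multiply by $A$ and average over $e$ to conclude.
\end{proof}

\begin{lemma}\label{lem:good}
Let $x$ be uniform in $K$, and let $\Pi$ be independent of $x$ with law $\mathrm d\Pi$. Let $A$ and $L$ be the area and the diameter of the section $S=K\cap(x+\Pi)$. Then
\[
\mathbb P\big(L^3/A\le256\pi\,T\big)\ge\tfrac12 .
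\]
\end{lemma}

\begin{proof}
Given $S$, the point $x$ is uniform in $S$. Let $\Sigma_S$ be its conditional covariance, and let $\bar x$ be the center of mass of $K$. By \eqref{kls} in dimension two,
\[
L^2\le32\tr\Sigma_S\le32\,\E\big(|x-\bar x|^2\,\big|\,S\big).
\]
So $\E L^2\le32n\CP$ by Lemma \ref{lem:geom}.

Let $\theta$ be uniform on the unit circle of $\Pi$. We apply \eqref{dm} and \eqref{santalo} in $S$, where the constant in \eqref{cosine} is $1/\pi$, and then in $K$. This gives
\[
\E\Big(\frac1{\ell(x,\theta)}\,\Big|\,S\Big)=\frac{\text{perimeter of }S}{\pi A}\ge\frac{2L}{\pi A},
\qquad
\E\,\frac1{\ell(x,\theta)}=\frac{\kappa\,\sigma(\p K)}{|K|}\le\frac{\kappa n}{r}.
\]
Hence $\E(L/A)\le\pi\kappa n/(2r)$. By Markov's inequality, each of the events
\[
L^2\le128\,n\CP,\qquad L/A\le2\pi\kappa n/r
\]
has probability at least $3/4$. On their intersection, $L^3/A\le256\pi T$.
\end{proof}

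\begin{proof}[\textbf{Proof of Proposition \ref{prop:odd}}]
Put $c_0:=\langle|F|\rangle$. Since $\cE^-(|f|)\le\cE^+(f)$, Proposition \ref{prop:bulk} applied to $|f|$ gives
\begin{equation}\label{modulus}
\big\||F|-c_0\big\|^2\le C\,T\,\cE^+(f).
\end{equation}
Let $(x,\Pi,\theta)$ be as in the proof of Lemma \ref{lem:good}, and let $\mathcal G$ be the event in that lemma. It depends only on $S$. We apply Lemma \ref{lem:oddplane} in each section belonging to $\mathcal G$ and integrate with \eqref{sections}. This gives
\[
|K|\;\E\big(\mathbf 1_{\mathcal G}\,F(x,\theta)^2\big)\le C\,T\,\cE^+(f).
\]
Since $\mathbb P(\mathcal G)\ge1/2$ and $c_0^2\le2F^2+2(|F|-c_0)^2$,
\[
\tfrac12\,c_0^2\,|K|\le2|K|\;\E\big(\mathbf 1_{\mathcal G}F^2\big)+2\big\||F|-c_0\big\|^2\le C\,T\,\cE^+(f).
\]
The proposition follows from this bound, \eqref{modulus}, and $\|F\|^2=c_0^2|K|+\||F|-c_0\|^2$.
\end{proof}

\section{Spectral gap and mixing}

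\begin{proof}[\textbf{Proof of Theorem \ref{thm:gap}}]
Let $f$ be bounded with $\int f\dd\sigma=0$. We apply Proposition \ref{prop:wall} to $f-\langle F\rangle$ and use Proposition \ref{prop:bulk}:
\[
|f|_\sigma^2\le|f-\langle F\rangle|_\sigma^2\le C\,\frac{nT}{r}\,\cE^-(f).
\]
Next we apply Proposition \ref{prop:wall} to $|f|$, and use Proposition \ref{prop:odd} together with $\cE^-(|f|)\le\cE^+(f)$:
\[
|f|_\sigma^2\le C\,\frac{nT}{r}\,\cE^+(f).
\]
By \eqref{kappa} and \eqref{defT},
\[
2\kappa\,\frac{nT}{r}=\frac{2\kappa^2n^3\CP}{r^2}\le\frac{n^2\CP}{2r^2}.
\]
So \eqref{forms} gives, for both signs,
\[
\big(f,(I\pm P)f\big)_\sigma\ge c\,\frac{r^2}{n^2\CP}\,|f|_\sigma^2 .
\]
Bounded functions are dense in $L^2_0(\sigma)$, and $P$ is self-adjoint. This proves \eqref{gap}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:mix}}]
Let $\mu=\rho\,\bar\sigma$ be a measure of mass $\alpha\le1$ with $0\le\rho\le M$. By self-adjointness, $\mu P^k$ has density $P^k\rho$. Therefore
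\begin{equation}\label{l2mix}
\|\mu P^k-\alpha\bar\sigma\|_{\rm TV}\le\|P^k(\rho-\alpha)\|_{L^2(\bar\sigma)}\le e^{-\gamma k}\|\rho\|_{L^2(\bar\sigma)}\le\sqrt M\,e^{-\gamma k}.
\end{equation}
This is the first bound. Surface area is monotone on convex bodies, so $\sigma(\p K)\le s_nD^{n-1}$. Since $h_a(x)\le|a-x|$, \eqref{solid} shows that the end of a random ray has density at most $(D/\delta)^{n-1}$ with respect to $\bar\sigma$.

For the second bound, we split $P(p,\cdot)$ according to whether $|q-p|<\delta$. By \eqref{kernel}, the part with $|q-p|\ge\delta$ has density at most $\kappa^{-1}(D/\delta)^{n-1}$ with respect to $\bar\sigma$, and we apply \eqref{l2mix} to it. The other part contributes at most its mass.

In the polytope case every flight from $p$ ends on another facet, so $|X_1-p|\ge\delta$. The stated number of reflections then follows from \eqref{gap} and \eqref{kappa}.
\end{proof}

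\begin{proof}[\textbf{Proof of Theorem \ref{thm:sharp}}]
The box has $\CP=4a^2/\pi^2$ and $\sigma(\p K)\ge(n-1)|K|$. We test with $f(x)=x_n$, which has mean zero and satisfies
\[
|f|_\sigma^2\ge\frac{a^2}{3}\,\sigma(\p K)\ge\frac{a^2}{3}(n-1)|K| .
\]
Write $|\omega'|_1=\sum_{i<n}|\omega_i|$. The fraction of points $x\in K$ with $\tf(x,\omega)>t$ is at most
\[
\prod_{i<n}\big(1-t|\omega_i|/2\big)_+\le e^{-t|\omega'|_1/2}.
\]
So the mean of $\tf(\cdot,\omega)$ over $K$ is at most $2/|\omega'|_1$. By \eqref{santalo} and the symmetry $\omega\mapsto-\omega$,
\[
\cE^-(f)=\int\ell^2\omega_n^2\dd m=2\int_K\int\tf\,\omega_n^2\dd\omega\dd x
\le4|K|\int\frac{\omega_n^2}{|\omega'|_1}\dd\omega=\frac{4|K|}{\E|G|}\;\E\,\frac1{|G'|_1},
\]
where $G=(G',G_n)$ is a standard Gaussian vector.

Put $j=\lfloor(n-1)/2\rfloor\ge n/4$ and $Y_i=|G_{2i-1}|+|G_{2i}|$ for $i\le j$. Then $\E Y_i^{-1}<\infty$, and by convexity $|G'|_1^{-1}\le j^{-2}\sum_iY_i^{-1}$. Hence $\E|G'|_1^{-1}\le C/n$. By \eqref{forms} and \eqref{kappa},
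\[
\big(f,(I-P)f\big)_\sigma\le\frac{C|K|}{n}.
\]
Dividing by $|f|_\sigma^2$, we obtain $\gamma(K)\le C/(n^2a^2)$.
\end{proof}

\end{document}
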